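\documentclass[12pt]{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\begin{document}

\baselineskip=16pt

\title{Diffeomorphisms and products of two flows}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every diffeomorphism of $S^n$, $n\geq 3$, isotopic to
the identity is a product of two time one maps of smooth vector
fields. On any closed manifold of odd dimension $n\geq 3$, three such
maps always suffice, and two suffice for an open dense set of
diffeomorphisms.
\\

\noindent
\textsc{R\'esum\'e.} Tout diff\'eomorphisme de $S^n$, $n\geq 3$,
isotope \`a l'identit\'e est produit de deux flots au temps un. Sur
une vari\'et\'e ferm\'ee de dimension impaire $n\geq 3$, trois flots
suffisent toujours, et deux suffisent g\'en\'eriquement.
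\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\geq 3$, not
necessarily orientable. All manifolds, diffeomorphisms and vector
fields are $C^\infty$. For an open subset $U\subset M$, let $D(U)$ be
the group of diffeomorphisms which are joined to the identity by an
isotopy with compact support in $U$. Put $G=D(M)$. Conjugacy will
always mean conjugacy in $G$.

An \textit{exponential} is the time one map $\exp(X)$ of a time
independent vector field $X$ on $M$. Not every element of $G$ is an
exponential: an exponential has no isolated periodic point of least
period two. Palis \cite{Pa} showed that exponentials are rare. On the
other hand, they generate $G$, because $G$ is simple by a theorem of
Thurston \cite{Th}. The problem is to find how many of them are
needed.

In a connected Lie group of finite dimension two exponentials suffice
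\cite{Wu}. Haller and Teichmann \cite{HT} decomposed the elements of
$G$ near the identity into a number of exponentials which depends on
$M$. The existence of a bound valid on all of $G$ follows from work of
Burago, Ivanov and Polterovich \cite{BIP} for spheres and
$3$--manifolds, and from work of Tsuboi \cite{Ts1,Ts2} for manifolds
of odd dimension.

We shall show that $f\in G$ is a product of two exponentials in each
of the following cases (Theorem \ref{thm1}):
\begin{itemize}
\item[(I)] $M=S^n$, and $f$ is arbitrary;
\item[(II)] $n$ is odd, and the fixed point set of $f$ has Hausdorff
dimension less than $(n+1)/2$.
\end{itemize}
This solves the problem for spheres of dimension at least three. The
two factors lie in conjugacy classes which do not depend on $f$. For
spheres we thus obtain analogues of Thompson's conjecture and of the
Waring type theorem of Larsen, Shalev and Tiep \cite{LST} on finite
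simple groups (Corollary \ref{cor1}). In odd dimension, three
exponentials suffice without any hypothesis on $f$ (Corollary
\ref{cor2}). We do not decide whether two always suffice there, and
we do not treat even dimensional manifolds other than spheres.

We look for $g\in G$ such that $g$ and $fg$ are both conjugate to the
time one map of a flow which runs from a repeller to an attractor.
This idea was used by Tsuboi \cite{Ts3} for homeomorphisms of spheres.
In the smooth category it meets an infinite dimensional obstruction of
the kind introduced by Mather \cite{Ma}. We remove the obstruction by
making an orbit of $g$ and an orbit of $fg$ visit the same eight balls
in different orders. The use of dual skeleta and of finger moves
follows \cite{BIP,Ts1}.

Besides isotopy extension and the disc theorem \cite[Chapter 8]{Hi},
we need two known facts.
\begin{itemize}
\item[(F1)] If $U$ is diffeomorphic to $\mathbb R^n$, then every
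element of $D(U)$ is a product of two commutators in $D(U)$
\cite[Theorem 1.18]{BIP}.
\item[(F2)] Let a compact set be covered by open sets
$U_1,\ldots,U_m$. Every diffeomorphism supported in this compact set
and sufficiently $C^1$--close to the identity is a product
$c_1\cdots c_m$ with $c_a\in D(U_a)$ (see the proof of
\cite[Lemma 2.1.8]{Ba}).
\end{itemize}

\section{Flows with a small attractor and a small repeller}

\begin{lemma}\label{lem1}
Suppose that $M=S^n$ or that $n$ is odd. Then there are a flow
$\varphi_t$ on $M$ and disjoint invariant sets $A$ and $R$, each a
smoothly embedded finite complex of dimension less than $n/2$, such
that
\begin{itemize}
\item $\varphi_t$ converges to a continuous map
$M\setminus R\to A$ as $t\to+\infty$, uniformly on compact subsets of
$M\setminus R$, and
\item $\varphi_{-t}(x)$ approaches $R$ as $t\to+\infty$, uniformly on
compact subsets of $M\setminus A$.
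\end{itemize}
\end{lemma}

\begin{proof}
On $S^n=\mathbb R^n\cup\{\infty\}$ take
$\varphi_t(x)=\lambda^tx$ with any $0<\lambda<1$. Then $A=\{0\}$ and
$R=\{\infty\}$.

Let $n=2k+1$, and choose a smooth triangulation of $M$. Let $A$ be the
$k$--skeleton and $R$ the dual $k$--skeleton. Let $d:M\to[0,1]$ be the
function which is affine on each simplex of the barycentric
subdivision, equal to $0$ on $A$ and equal to $1$ on $R$. A point
$x\notin A\cup R$ lies on a segment from $R$ to $A$ in the smallest
simplex containing $x$. The velocity of this segment has length
bounded independently of $x$, and the derivative of $d$ along it is
$-1$ in every closed simplex containing $x$. Extend these vectors
locally and use a partition of unity. We get a bounded smooth vector
field $\xi$ on $M\setminus(A\cup R)$ along which the Lipschitz
function $d$ decreases with speed at least $1/2$.

Multiply $\xi$ by a positive function which decays so fast at
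$A\cup R$ that the product extends smoothly by zero. Let $\varphi_t$
be its flow. Then $d\circ\varphi_t\to 0$ locally uniformly off $R$,
and $d\circ\varphi_{-t}\to 1$ locally uniformly off $A$. The length of
the forward trajectory of any $x\notin R$ is at most a constant times
$d(x)$. This gives the uniform convergence.
\end{proof}

From now on we use the first of these flows in case (I) and the second
in case (II). Put
$$
\alpha\,=\,\varphi_1\,.
$$
The flow on $M\setminus(A\cup R)$ is free and proper with compact
quotient, so it has a compact smooth cross section. Any translate of
this section divides $M$ into a neighborhood of $A$ and a neighborhood
of $R$. We call these neighborhoods, and their images under
diffeomorphisms, \textit{collared}. They can be taken arbitrarily
small. Since $A$ and $R$ have codimension at least two, a connected
$n$--manifold stays connected when finitely many disjoint closed
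collared neighborhoods and closed balls are removed from it. If it was
nonorientable, it stays nonorientable.

Given $f\in G$ and $Y\subset M$, write
$Y^+=f^{-1}(Y)\cup Y\cup f(Y)$.

\begin{lemma}\label{lem2}
Let $f\neq 1$ be as in {\rm (I)} or {\rm (II)}. After replacing $f$
by a conjugate, we have
\begin{equation}\label{e1}
A\cap f(A)\,=\,R\cap f(R)\,=\,A^+\cap R^+\,=\,\emptyset\,,
\end{equation}
and there is an isotopy $V_t$ from $1$ to $f^{-1}$ with
$V_t(R)\cap A=\emptyset$ for all $t$.
\end{lemma}

\begin{proof}
In case (I), conjugation lets us choose the points $A$ and $R$ freely.
Take two points which are not fixed by $f$, with $R\neq f^j(A)$ for
$|j|\leq 2$. A generic isotopy from $1$ to $f^{-1}$ has the required
property.

Consider case (II), with $n=2k+1$. Conjugating $f$ amounts to moving
$A\cup R$. A generic small motion makes $A\cup R$ disjoint from the
fixed point set, since the two dimensions add up to less than $n$.
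Each condition in \eqref{e1} then concerns pairs of distinct points of
$A\cup R$. As $2k<n$, these conditions hold after a second generic
small motion.

Put $V=f^{-1}$. During a generic isotopy from $1$ to $V$, the image of
$R$ meets $A$ finitely many times. Each time, an open $k$--simplex
passes transversally through another one. We show that the number of
these crossings can be lowered by conjugation, keeping
$V(A)\cap A=V(R)\cap A=\emptyset$.

Just after the last crossing, join the two simplices by a short arc.
Pushing the moving simplex back along this arc undoes the crossing.
The remaining motion of $R$ extends to an ambient isotopy supported
off $A$, which carries the arc to an arc $\delta$ from $V(R)$ to $A$.
Let $\psi$ be the finger move which pushes $V(R)$ along $\delta$ and
across $A$. Then $\psi V$ is joined to $1$ by an isotopy with one
crossing fewer. Here $\delta$ may be perturbed, and $\psi$ may be
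taken in $D(O)$ for any neighborhood $O$ of $\delta$.

The ends of $V^{-1}(\delta)$ lie in $R$ and $V^{-1}(A)$, hence off
$A$. Since $k+1<n$, we may suppose that the whole arc
$V^{-1}(\delta)$ misses $A$. For small $O$ we get
$$
b\,:=\,V^{-1}\psi V\,\in\,D(M\setminus A)\,.
$$
Now $b^{-1}Vb$ is joined to $Vb=\psi V$ by an isotopy without
crossings. As $b$ fixes $A$, this conjugate of $V$ still moves $A$ off
itself.

By induction we remove all crossings. Their absence is an open
condition, so a last small conjugation restores \eqref{e1}.
\end{proof}

The next lemma is the only source of conjugacies that we need.

\begin{lemma}\label{lem3}
Let $h\in G$, and let $U$ be an open set such that
$U,h(U),\ldots,h^r(U)$ are pairwise disjoint. Let
$c_0,\ldots,c_r\in D(U)$ satisfy $c_r\cdots c_1c_0=1$, and put
$v=\prod_j h^jc_jh^{-j}$. Then $hv$ is conjugate to $h$.
\end{lemma}

\begin{proof}
Put $q=\prod_{j=1}^r h^j(c_{j-1}\cdots c_0)h^{-j}\in G$. On $h^j(U)$,
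$0\leq j\leq r$, both $qh$ and $hvq$ are equal to
$h^{j+1}(c_j\cdots c_0)h^{-j}$. Elsewhere both are equal to $h$.
\end{proof}

\section{Pairs of diffeomorphisms with a given quotient}

Let $f$ and $V_t$ be as in the conclusion of Lemma \ref{lem2}. We make
the following choices, in this order.
\begin{itemize}
\item A point $p$ with $f(p)\neq p$ and
$\{p\}^+\cap(A^+\cup R^+)=\emptyset$.
\item A closed collared neighborhood $N$ of $R$ such that
$N\cap f(N)=\emptyset$, the set $N^+$ misses $A^+\cup\{p\}^+$, and all
the sets $V_t(N)$ miss $A$.
\item A connected open set $E\supset N\cup\{p\}^+$ whose closure
misses $A^+$.
\item An open collared neighborhood $T$ of $A$ such that
$\overline T\cap f(\overline T)=\emptyset$, the set $\overline T{}^+$
misses $\overline E\cup N^+$, and all the sets $V_t(N)$ miss
$\overline T$.
\end{itemize}
Put $T_1=T$ and $T_2=f(T)$. Fix $s=\varphi_{-t_0}$ with $t_0\geq 1$ so
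large that the collared neighborhood
$$
K\,:=\,s(M\setminus T)
$$
of $R$ lies in the interior of $N$.

A pair $g_1,\ g_2=fg_1$ of elements of $G$ will be called
\textit{admissible} if the following hold for $i=1,2$:
\begin{itemize}
\item[(a)] $g_i\in(j_i\alpha j_i^{-1})\,D(M\setminus R_i)$ for some
$j_i\in G$, where $R_i:=j_i(R)\subset N$;
\item[(b)] $g_i(\overline T_1\cup\overline T_2)\subset T_i$;
\item[(c)] every compact subset of $M\setminus R_i$ is mapped into
$T_i$ by some positive power of $g_i$.
\end{itemize}

\begin{lemma}\label{lem4}
There is an admissible pair such that, for $i=1,2$,
\begin{equation}\label{e2}
g_i^{-1}(M\setminus T_i)\,=\,K\,,\qquad
\bigcap_{r\geq 0}g_i^{-r}(N)\,=\,R_i\,.
\end{equation}
\end{lemma}

\begin{proof}
The isotopy $\varphi_{-t}$, $1\leq t\leq t_0$, joins $\alpha^{-1}$ to
$s$, and the isotopy $sV_t$ joins $s$ to $sf^{-1}$. All these
diffeomorphisms map $N$ into its interior. By isotopy extension,
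$$
s\,=\,j_1\alpha^{-1}d_1\,,\qquad sf^{-1}\,=\,j_2\alpha^{-1}d_2
$$
with $j_i\in D(\operatorname{int}N)$ and $d_i\in D(M\setminus N)$.
Define
$$
g_1^{-1}\,=\,s\,j_1^{-1}\,(f^{-1}j_2^{-1}f)\,,\qquad g_2\,=\,fg_1\,.
$$
Since $f(N)$ and $f^{-1}(N)$ miss $N$, we obtain
\begin{align*}
g_1^{-1}&=(j_1\alpha^{-1}j_1^{-1})\;d_1\,(f^{-1}j_2^{-1}f)\,,\\
g_2^{-1}&=(j_2\alpha^{-1}j_2^{-1})\;d_2\,(fj_1^{-1}f^{-1})\,.
\end{align*}
In each line the last two factors belong to $D(M\setminus N)$. This
proves (a). It also shows that $g_i^{-1}=j_i\alpha^{-1}j_i^{-1}$ on
$N$, which gives the second equality in \eqref{e2}. The first equality
holds because $j_1$ and $f^{-1}j_2f$ are supported off $T$. So
$g_i(M\setminus N)\subset T_i$, and (b) and (c) follow.
\end{proof}

Take such a pair. Choose closed balls $B_1,\ldots,B_m\subset T_2$
whose interiors cover $g_2(\overline T_2)$, and put
$$
S_a\,=\,g_1^a(B_a)\,,\qquad 1\leq a\leq m\,.
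$$
By (b), the sets $g_1^r(T_2)$, $r\geq 0$, are pairwise disjoint. Hence
the $S_a$ are disjoint closed balls in $T_1$.

A \textit{chain} for a diffeomorphism $h$ is a finite sequence of
disjoint parametrized closed balls, each of which is mapped by $h$
onto the next one with the parametrization preserved. The image of a
parametrized ball under $f^{\pm1}$ is given the image parametrization.

\begin{lemma}\label{lem5}
There is $\pi\in D(E)$ such that the pair $g_1\pi,\ g_2\pi$ is
admissible and has the following property. For each $a$ there are
parametrized balls $Z_1,\ldots,Z_8,Y_1,\ldots,Y_8$ and a
parametrization of $S_a$ such that
\begin{equation}\label{e3}
Z_1,\ Y_1,\ Z_2,\ Y_2,\ \ldots,\ Z_7,\ Y_7,\ Z_8
\end{equation}
is a chain for $g_1\pi$, and
\begin{equation}\label{e4}
Z_8,\ f(Y_8),\ Z_6,\ f(Y_6),\ \ldots,\ Z_1,\ f(Y_1),\ S_a
\end{equation}
is a chain for $g_2\pi$, where the indices in \eqref{e4} occur in the
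order $8,6,7,5,4,2,3,1$. The balls $Z_j$, $Y_j$, $f(Y_j)$, for all $j$
and all $a$, lie in $E$ and are pairwise disjoint.
\end{lemma}

\begin{proof}
For each $a$ choose points $z_1,\ldots,z_8,y_1,\ldots,y_8$ very close
to $p$. Take all these $16m$ points distinct, and such that $f^2$ maps
no $y$--point to a $z$--point. A \textit{link} is one of the following
pairs, consisting of a source and a target:
$$
(z_j,\,y_j)\,,\qquad (y_j,\,z_{j+1})\ \ (j<8)\,,\qquad
(f(y_j),\,f^{-1}(z_j'))\,.
$$
Here $z_j'$ is the term which follows $z_j$ in the sequence
$$
z_8,\ z_6,\ z_7,\ z_5,\ z_4,\ z_2,\ z_3,\ z_1,\ S_a\,.
$$
The sources are distinct points of $E\setminus N$. The targets are
disjoint points and balls outside $\overline T\cup N^+$.

Put $f_1=1$ and $f_2=f$, so that $g_i=f_ig_1$. Write $L'\prec_iL$ if
$f_i$ maps the target of the link $L'$ to the source of the link $L$.
By the choice of the points, this happens only for consecutive steps
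of the sequence $z_1,y_1,\ldots,z_8,y_8$ when $i=1$, and of the
sequence corresponding to \eqref{e4} when $i=2$. So neither relation
has a cycle.

For each link $L$, let $\sigma_L$ be the union of its target and an
arc which joins the target to $\partial T$ outside
$T\cup N\cup f^{-1}(N)$ and meets $\partial T$ only at its end. By
\eqref{e2}, the set $g_1^{-1}(\sigma_L)$ lies in $K$ and ends on
$\partial K$. Continue it from there by an arc $\tau_L$ which runs in
$E\setminus K$ to the source of $L$. These arcs exist by the
connectedness noted after Lemma \ref{lem1}. Since $n\geq 3$, we can
arrange that the $\sigma_L$ are pairwise disjoint, that the $\tau_L$
are pairwise disjoint, and that
\begin{equation}\label{e5}
\tau_L\cap f_i(\sigma_{L'})\,=\,\emptyset\quad
\text{unless } L'\prec_iL\,.
\end{equation}
(The balls $S_a$ and $f^{-1}(S_a)$ lie in $T^+$, so they miss $E$.)

Let $O_L\subset E$ be disjoint thin open balls around the sets
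$g_1^{-1}(\sigma_L)\cup\tau_L$. If they are thin enough, then
$g_i(O_L)$ misses $N$, and \eqref{e5} gives
\begin{equation}\label{e6}
(O_L\setminus N)\cap g_i(O_{L'})\,=\,\emptyset\quad
\text{unless } L'\prec_iL\,.
\end{equation}

Replace $z_j$ and $y_j$ by tiny parametrized balls $Z_j$ and $Y_j$
around them, and parametrize $S_a$. Then each $O_L$ contains two
parametrized balls, namely the source of $L$ and the preimage under
$g_1$ of its target. We may assume that these two are equally oriented
in $O_L$. Indeed, if $M$ is oriented, take all parametrizations
positive. If $M$ is nonorientable, fix their orientations beforehand
and insert an orientation reversing loop in $\sigma_L$ where needed.
By the disc theorem, some $\pi_L\in D(O_L)$ maps the first ball to the
second, preserving the parametrization. For $\pi=\prod_L\pi_L$ the
sequences \eqref{e3} and \eqref{e4} are chains.

It remains to check admissibility. The sets $O_L$ miss
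$g_i^{-1}(N)\supset R_i$ and $\overline T_1\cup\overline T_2$. Hence
(a) and (b) persist, and $(g_i\pi)^{-1}=g_i^{-1}$ on $N$. The map
$(g_i\pi)^{-1}$ sends a point of $M\setminus T_i$ into $O_L$ if the
point lies in $g_i(O_L)$, and into $K$ if it lies in no such set. By
\eqref{e6}, a point of $O_L$ is sent into $N$ or into some $O_{L'}$
with $L'\prec_iL$. As $\prec_i$ has no cycle, there is $r$ with
$(g_i\pi)^{-r}(M\setminus T_i)\subset N$. Therefore
$(g_i\pi)^r(M\setminus N)\subset T_i$. Together with the second
equality in \eqref{e2}, this proves (c).
\end{proof}

\section{Diffeomorphisms and products of two flows}

\begin{theorem}\label{thm1}
Let $M$ be a closed connected manifold of dimension $n\geq 3$, and let
$f\in G$. Assume that $M=S^n$, or that $n$ is odd and the fixed point
set of $f$ has Hausdorff dimension less than $(n+1)/2$. Then $f$ is
the product of a conjugate of $\alpha$ and a conjugate of
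$\alpha^{-1}$. In particular,
$$
f\,=\,\exp(X)\circ\exp(Y)
$$
for two smooth vector fields $X$ and $Y$ on $M$.
\end{theorem}

\begin{proof}
We may assume that $f\neq 1$ and that $f$ satisfies the conclusion of
Lemma \ref{lem2}. Let $g_1,\ g_2=fg_1$ now denote the admissible pair
given by Lemma \ref{lem5}. It agrees with the previous pair on
$\overline T_1\cup\overline T_2$, so we still have $S_a=g_1^a(B_a)$.
It is enough to multiply $g_1$ and $g_2$ on the right by a common
element of $G$ so that both become conjugate to $\alpha$. We do this
in four steps.

\smallskip\noindent\textit{Step 1.}
Put $T_i'=g_i^m(T_i)$. Conjugate the decomposition in (a) by a high
power of $g_i$. By (b) and (c) we get
$$
g_i\,=\,\beta_iu_i\,,\qquad u_i\in D(T_i')\,,
$$
where $\beta_i$ is a conjugate of $\alpha$ with repeller $R_i$. The
map $u_i$ preserves $T_1$, $T_2$ and the nested sets $g_i^r(T_i)$,
$0\leq r\leq m$. Hence $\beta_i(T_1\cup T_2)\subset T_i$, and
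$\beta_i^r(T_1\cup T_2)\subset T_i'$ for $r>m$. In particular the sets
$\beta_1^r(T_2)$, $r\geq 0$, are pairwise disjoint, and so are the
sets $\beta_2^r(T_1)$. Put
$$
u_3\,=\,\beta_1^{m+1}u_2\,\beta_1^{-m-1}\,\in\,D(T_1')\,,\qquad
u\,=\,u_1^{-1}u_2^{-1}u_3\,,\qquad h_i\,=\,g_iu\,.
$$
Then $h_1=\beta_1u_2^{-1}u_3$ is conjugate to $\alpha$ by Lemma
\ref{lem3}. Since $u_1$ and $u_2$ commute,
$$
h_2\,=\,\beta_2e\,,\qquad e\,=\,u_1^{-1}u_3\,\in\,D(T_1)\,.
$$
The map $u$ is supported in $T_1'\cup T_2'$, which misses $g_1^r(T_2)$
for $1\leq r\leq m$. Therefore the balls $B_a'=u^{-1}(B_a)\subset T_2$
satisfy $h_1^a(B_a')=S_a$. Their interiors still cover
$g_2(\overline T_2)$.

\smallskip\noindent\textit{Step 2.}
By Lemma \ref{lem1}, the maps $\beta_2^r$ converge uniformly on
$\overline T_1$ to a continuous map with values in
$g_2(\overline T_2)$. So there are an integer $r_0\geq 1$ and an open
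cover $U_1,\ldots,U_m$ of $T_1$ by subsets of $T_1$ such that
$$
\beta_2^r(U_a)\,\subset\,\operatorname{int}B_a'\qquad
\text{for all } r\geq r_0\,.
$$
Subdivide an isotopy from $1$ to $e^{-1}$ supported in $T_1$. By (F2)
we obtain
$$
e^{-1}\,=\,c_\ell\cdots c_1\,,\qquad
c_j\,=\,c_{j1}\cdots c_{jm}\,,\qquad c_{ja}\in D(U_a)\,.
$$
Define
$$
v\,=\,\prod_{j=1}^{\ell}\beta_2^{r_0+j}c_j\,\beta_2^{-r_0-j}\,,\qquad
v_a\,=\,\prod_{j=1}^{\ell}\beta_2^{r_0+j}c_{ja}\,\beta_2^{-r_0-j}\,.
$$
By Lemma \ref{lem3}, the map $h_2v=\beta_2ev$ is conjugate to
$\alpha$. Factors with different $j$ have disjoint supports.
Therefore, however large $\ell$ may be,
$$
v\,=\,v_1\cdots v_m\,,\qquad v_a\in D(\operatorname{int}B_a')\,.
$$

\smallskip\noindent\textit{Step 3.}
Put
$$
s_a\,=\,h_1^av_a^{-1}h_1^{-a}\,\in\,D(\operatorname{int}S_a)\,,\qquad
v'\,=\,s_1\cdots s_m\,.
$$
The sets $h_1^r(T_2)$, $r\geq 0$, are pairwise disjoint, and
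$v_m^{-1}\cdots v_1^{-1}v=1$. By Lemma \ref{lem3}, the map $h_1vv'$ is
conjugate to $h_1$, hence to $\alpha$.

\smallskip\noindent\textit{Step 4.}
The maps $u$, $v$ and $v'$ are supported in $T_1\cup T_2$, which
misses $E$. So \eqref{e3} is a chain for $h_1vv'$, and \eqref{e4} is a
chain for $h_2v$. Fix $a$, and identify all the balls of these two
chains by their parametrizations. By (F1),
$$
s_a^{-1}\,=\,x_1x_3x_1^{-1}x_3^{-1}\;x_5x_7x_5^{-1}x_7^{-1}
$$
with $x_1,x_3,x_5,x_7\in D(\operatorname{int}S_a)$. Put
$x_{2j}=x_{2j-1}^{-1}$. Then
\begin{equation}\label{e7}
x_8x_7\cdots x_2x_1\,=\,1\,,\qquad
s_a\,x_1x_3x_2x_4\,x_5x_7x_6x_8\,=\,1\,.
\end{equation}
Let $v''$ act as $x_j$ on $Z_j$, for all $j$ and all $a$, and as the
identity elsewhere. Apply Lemma \ref{lem3} to one chain at a time. The
first relation in \eqref{e7} shows that $(h_1vv')v''$ is conjugate to
$h_1vv'$. The second shows that $(h_2v)v'v''$ is conjugate to $h_2v$.

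Thus $g=h_1vv'v''$ and $fg=h_2vv'v''$ are both conjugate to $\alpha$,
and $f=(fg)g^{-1}$. Conjugates and inverses of exponentials are
exponentials, so the proof is complete.
\end{proof}

\begin{corollary}\label{cor1}
Let $M=S^n$ with $n\geq 3$. If $C$ is the conjugacy class of a
dilation $x\mapsto\lambda x$, $0<\lambda<1$, then $C\cdot C=G$. For
every nontrivial word $w$ in a free group, each element of $G$ is a
product of two values of $w$.
\end{corollary}

\begin{proof}
A dilation is conjugate to its inverse by a rotation which exchanges
$0$ and $\infty$. So the first assertion follows from Theorem
\ref{thm1}. Evaluate $w$ on free generators of a Schottky subgroup of
$\mathrm{PSL}_2(\mathbb R)$, acting on $S^n$ by M\"obius
transformations. The value is hyperbolic, hence conjugate to a
dilation. The set of values of $w$ is invariant under conjugation, so
it contains one of the classes $C$.
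\end{proof}

\begin{corollary}\label{cor2}
Let $n\geq 3$ be odd. Then the products of two exponentials contain an
open dense subset of $G$, and every element of $G$ is a product of
three exponentials.
\end{corollary}

\begin{proof}
The diffeomorphisms whose graph is transverse to the diagonal form an
open subset of $G$. They have finitely many fixed points, so Theorem
\ref{thm1} applies to them. Let $f\in G$ be arbitrary, and let $X$
range over a finite dimensional space of vector fields which spans
every tangent space. By Sard's theorem, $f\circ\exp(X)$ belongs to
this open subset for almost all small $X$. Both assertions follow.
\end{proof}

\end{document}
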